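# Real pole-free solutions of the Painlevé I and II hierarchies and a characterization of the higher-order Tracy–Widom distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The higher-order Tracy–Widom distributions are built from a real solution $\mathsf q$, without real poles, of an even member of the Painlevé I hierarchy. We prove that $\mathsf q$ is the only real solution with finitely many real poles, with no assumption on growth or asymptotics. This settles the uniqueness conjecture of Brézin, Marinari and Parisi and of Dubrovin, for every even member. The odd members have no such solution. We also classify the real pole-free solutions of the whole Painlevé II hierarchy, and of a coupled system whose solutions turn out to be exactly the deformed higher-order Tracy–Widom determinants. These results follow from a converse to the vanishing lemma: absence of real poles forces the monodromy data to be positive.

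## 1 Introduction and statement of results

Consider Hermitian matrices of size $\mathsf n$ with law proportional to $e^{-\mathsf n\operatorname{tr}V(M)}dM$, where $V$ is real analytic and confining. If the limiting eigenvalue density vanishes like a square root at its right edge, the rescaled largest eigenvalue converges to the Tracy–Widom law [TW94]

$$F_{\rm TW}(s)=\exp\Big(-\int_s^\infty (x-s)u(x)^2dx\Big),\qquad u''=xu+2u^3. \tag{1.1}$$

This formula determines the law because a theorem of Hastings and McLeod [HM80] singles out $u$ among the solutions of the differential equation.

The density may instead vanish to order $(4k+1)/2$. The Airy kernel is then replaced by a kernel $K^{(k)}$; see [CV07b] for $k=1$ and [DDL26] for general $k$. Its Fredholm determinants $\det(I-\mathbb K^{(k)}_s)$ on $L^2(s,\infty)$ are the higher-order Tracy–Widom distributions. Claeys, Its and Krasovsky [CIK10] related them to the Painlevé II hierarchy, and Dai, Long, Xu, Yao and Zhang [DLXYZ25] found the constant in their large gap asymptotics. The kernel and the constant are both expressed through one function: a real solution $\mathsf q$ of the equation $\mathrm P_{\rm I}^{2k}$ that has no real poles.

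This function is defined by prescribing Stokes multipliers, and it has long been expected that regularity alone determines it. The conjecture goes back to Brézin, Marinari and Parisi [BMP90]. In Part 2 of his Main Conjecture, Dubrovin [Du06] asserted that $\mathrm P_{\rm I}^2$ has exactly one real solution that is smooth on the real line.

Existence was proved by Claeys and Vanlessen [CV07a], and for all even members by Claeys [Cl12], who expected it to fail for the odd members. Uniqueness has been obtained for solutions assumed to have prescribed algebraic asymptotics at both ends of the line; see Moore [Mo90], Kapaev [Ka95] and the recent account [Co26]. To our knowledge the unconditional statement has remained open. The difficulty is to exclude pole-free solutions that oscillate or grow in an unknown way.

In this paper we prove the conjecture and the corresponding classification theorems for the related hierarchies.

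### 1.1 Main results

Define differential polynomials $\mathcal L_j=\mathcal L_j(q)$ by

$$\mathcal D=\tfrac14\partial_x^3-2q\partial_x-q',\qquad \mathcal L_{-1}=4,\qquad \mathcal L_j'=\mathcal D\mathcal L_{j-1},\quad \mathcal L_j(0)=0\quad(j\ge0). \tag{1.2}$$

For real $t_1,\dots,t_{m-1}$, the equation $\mathrm P_{\rm I}^m$ is

$$x+\mathcal L_m(q)+\sum_{j=1}^{m-1}t_j\mathcal L_{j-1}(q)=0. \tag{1.3}$$

It has order $2m$, and its solutions are meromorphic in $\mathbb C$ [Sh04]. For $m=2k$, let $\mathsf q$ be the solution constructed in [Cl12]. It is real, has no real poles, and satisfies $\mathsf q\sim c_kx^{1/(2k+1)}$ as $x\to\pm\infty$, with $c_k>0$. For $k=0$, $\mathsf q=x/4$. Throughout, *pole-free* means real-valued and smooth on all of $\mathbb R$.

**Theorem 1.1.** *Let $m\ge1$ and $t_1,\dots,t_{m-1}\in\mathbb R$.*

1. *If $m$ is even, $\mathsf q$ is the only real solution of (1.3) with finitely many real poles.*
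2. *If $m$ is odd, every real solution has infinitely many poles on the positive axis.*
3. *If $m=2k$, the real solutions with finitely many poles on the positive axis correspond bijectively to $\mathbb C^k$ through their Stokes multipliers. Each satisfies $q-\mathsf q=\mathcal O(|x|^{-\infty})$ as $x\to+\infty$. The same holds for the negative axis and $x\to-\infty$.*

Part 1 with $m=2$ is Dubrovin's conjecture. Part 2 with $m=1$ is classical.

Next we extend the Hastings–McLeod theorem to the higher-order distributions. For $k\ge0$ and $s_1<\dots<s_n$, consider

$$x+\mathcal L_{2k}(q)+\sum_{j=1}^{2k-1}t_j\mathcal L_{j-1}(q)+4\sum_{l=1}^n\phi_l^2=0,\qquad \phi_l''=(s_l+2q)\phi_l . \tag{1.4}$$

For $k=0$ this is, after scaling, the coupled Painlevé II system of [CD18]. Put $I_l=(s_l,s_{l+1})$, with $s_0=-\infty$ and $s_{n+1}=+\infty$. Given $\gamma_0=0,\gamma_1,\dots,\gamma_n$, let $\gamma$ be the function equal to $\gamma_l$ on $I_l$. The kernel $K^{(k)}$, which depends on $x$ and the $t_j$, is recalled in (2.4).

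**Theorem 1.2.** *Up to the signs of the $\phi_l$, the pole-free solutions of (1.4) correspond bijectively to the sequences $0\le\gamma_1\le\dots\le\gamma_n\le1$. Under this correspondence*

$$q=\mathsf q-\partial_x^2\log D_\gamma,\qquad D_\gamma=\det\big(I-\gamma^{1/2}\,\mathbb K^{(k)}\gamma^{1/2}\big)_{L^2(s_1,\infty)} . \tag{1.5}$$

**Corollary 1.3.** *For $n=1$ and $s_1=s$, the system (1.4) has exactly one pole-free solution with $\phi_1>0$. For this solution,*

$$\det(I-\mathbb K_s^{(k)})=\exp\Big(-\int_x^\infty\!\!\int_y^\infty\big(q(z)-\mathsf q(z)\big)\,dz\,dy\Big). \tag{1.6}$$

For $k=0$ we have $q-\mathsf q=\phi_1^2$, and (1.6) is (1.1).

Up to scaling, the member of order $2m+2$ of the Painlevé II hierarchy is

$$(\partial_x-2u)\sum_{j=1}^{m+1}t_j\,\mathcal L_{j-1}\big(\tfrac12(u'+u^2)\big)=2(xu+\alpha),\qquad t_{m+1}\neq0. \tag{1.7}$$

For $m=0$ and $t_1=-1$ it reads $u''=2u^3+xu+\alpha$.

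**Theorem 1.4.** *Let $m\ge0$, and let $\alpha$ and the $t_j$ be real. If $|\alpha|\ge\frac12$, then (1.7) has exactly one pole-free solution. If $|\alpha|<\frac12$, its pole-free solutions correspond bijectively, through a Stokes multiplier, to the interval $[-\cos\pi\alpha,\cos\pi\alpha]$.*

Existence was known in several cases [CKV08, CIK10, CCG21]. For $m=0$ the classification can also be read off from the connection formulae in [FIKN06].

All these equations are instances of the system

$$x+\sum_{j=1}^{m+1}t_j\mathcal L_{j-1}(q)=2\sum_{l=1}^nr_l,\qquad \mathcal Dr_l=s_lr_l', \tag{1.8}$$

where $m,n\ge0$, the $t_j$ are real and $t_{m+1}\ne0$. It has the first integrals

$$\nu_l^2=r_l'^2-2r_lr_l''+4(s_l+2q)r_l^2,\qquad \operatorname{Re}\nu_l\ge0 . \tag{1.9}$$

With

$$\beta=\frac12\sum_{j=1}^{m+1}t_j\sum_{i=0}^{j-1}\mathcal L_{i-1}\zeta^{j-1-i}+\sum_{l=1}^n\frac{r_l}{\zeta-s_l}, \tag{1.10}$$

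its Lax pair is

$$\partial_xy=Ly,\quad \partial_\zeta y=Ay,\qquad L=\begin{pmatrix}0&1\\ \zeta+2q&0\end{pmatrix},\quad A=\begin{pmatrix}-\beta'/2&\beta\\ (\zeta+2q)\beta-\beta''/2&\beta'/2\end{pmatrix}. \tag{1.11}$$

Replacing $q(x),r_l(x),t_j$ by $q(-x),-r_l(-x),-t_j$ preserves (1.8). We may therefore assume $(-1)^mt_{m+1}>0$. Set $\vartheta=\pi/(2m+3)$ and

$$\theta=\sum_{j=1}^{m+1}\frac{4t_j}{2j+1}\zeta^{j+\frac12}+x\zeta^{\frac12},\qquad N=\frac1{\sqrt2}\begin{pmatrix}1&1\\-1&1\end{pmatrix}, \tag{1.12}$$

and consider the following Riemann–Hilbert (RH) problem.

**RH problem for $X$.**

(a) $X$ is analytic in $\mathbb C\setminus\mathbb R$, with continuous boundary values $X_\pm$ from $\mathbb C_\pm$ on each $I_l$.

(b) On $I_l$ we have $X_+=X_-J_l$, where

$$J_l=\begin{pmatrix}\rho_l&-iw_l\\-iv_l&\bar\rho_l\end{pmatrix},\qquad v_l,w_l\in\mathbb R,\quad |\rho_l|^2+v_lw_l=1 . \tag{1.13}$$

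(c) Let $\Omega_\pm=\{\pi-\vartheta<\pm\arg\zeta<\pi\}$. Let $T$ equal $\left(\begin{smallmatrix}1&0\\-i\rho_0&1\end{smallmatrix}\right)$ in $\Omega_+$, its complex conjugate in $\Omega_-$, and $I$ elsewhere. For some $h=h(x)$, uniformly as $\zeta\to\infty$,

$$XT=\zeta^{-\sigma_3/4}N\big(I-h\sigma_3\zeta^{-1/2}+\mathcal O(\zeta^{-1})\big)e^{-\theta\sigma_3}. \tag{1.14}$$

(d) $XP_l^{-1}$ is analytic at $s_l$. Here $P_l$ is a given local solution of (a) and (b) such that $\det P_l=1$, $\overline{P_l(\bar\zeta)}=P_l(\zeta)$, and $\partial_\zeta P_l\,P_l^{-1}$ has at most a simple pole.

The data $J_l,P_l$ do not depend on $x$. We call them *positive* if

- **(P1)** $v_l\ge0$ and $w_l\ge0$ for all $l$;
- **(P2)** $w_0=1$ and $\rho_n=1$, with $v_n=0$ if $m$ is even and $w_n=0$ if $m$ is odd;
- **(P3)** $|P_le_1|\,|P_le_2|=\mathcal O(|\zeta-s_l|^{-\delta})$ for some $\delta<1$.

**Theorem 1.5.** *Let $(-1)^mt_{m+1}>0$. For positive data, the RH problem has a unique solution for every real $x$, and it satisfies (1.11) with a pole-free solution of (1.8). Conversely, every pole-free solution of (1.8) with all $\nu_l\ne1$ arises in this way.*

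The first half follows the usual vanishing lemma argument [Zh89, DKMVZ99, Cl12]. The converse is the new part. The assumption $\nu_l\neq1$ is used only for (P3).

### 1.2 Strategy of the proof

Stokes multipliers are usually computed from the asymptotics of $q$, which are not available here. We use instead the spectral theory of $H=-\partial_x^2+2q$.

- A real solution without poles on a half-line grows at most polynomially. Otherwise a rescaling would produce a nonzero bounded real finite-gap potential with a completely degenerate spectral curve, and no such potential exists.
- Given this bound, $\partial_\zeta-A$ preserves square integrability at infinity. So the Weyl solutions of $H$, suitably normalized, solve the $\zeta$-equation.
- The imaginary part of a Weyl function has a fixed sign in the upper half-plane. This prevents the Stokes phenomenon there, and on the real axis it gives (P1).

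The rescaling uses the doubling argument of [PQS07] and the classical formula for the Green function of a finite-gap potential [GH03]. The second step is a continuous analogue of the differential equation for the Stieltjes transform of a semiclassical weight [Ma95].

**Organization of the paper.** Section 2 states five key lemmas and deduces the main results, except for Theorem 1.1(3). Section 3 contains preliminaries. The lemmas are proved in Sections 4–6, and Theorem 1.1(3) in Section 7.

**Notations.**

- Primes denote $x$-derivatives, and $\vec f=(f,f')^{\mathsf T}$.
- $e_1,e_2$ are the coordinate vectors, $\sigma_1,\sigma_3$ are Pauli matrices, and $(\psi,\chi)$ is the first row of $X$.
- A Herglotz function is an analytic map $F:\mathbb C_+\to\mathbb C_+$. For real $s$ it satisfies $c\varepsilon\le|F(s+i\varepsilon)|\le C/\varepsilon$ for $0<\varepsilon\le1$.

## 2 Key lemmas and proofs of the main results

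We use two families of solutions, both justified in Section 3.

*Weyl solutions.* Let $q$ be real with $|q|\le C(1+|x|)$ near $+\infty$. For $\zeta\in\mathbb C_+$, the equation

$$f''=(\zeta+2q)f \tag{2.1}$$

has, up to a factor, one nonzero solution that is square integrable at $+\infty$. Let $M_+=f'/f$ for this solution, and define $M_-$ in the same way at $-\infty$. Then $-M_+$ and $M_-$ are Herglotz functions of $\zeta$.

*Canonical solutions.* Let $S_j=\{|\arg\zeta-2j\vartheta|<\vartheta\}$. Say that $j$ has type $+$ if $(-1)^jt_{m+1}>0$, and type $-$ otherwise. For any solution of (1.8), the equation $\partial_\zeta y=Ay$ has a formal matrix solution of the form on the right of (1.14). In $S_j$, its first column is exponentially small if $j$ has type $+$, and its second column if $j$ has type $-$. Let $y_j$ be the unique solution asymptotic to that column in $S_j$, continued analytically to $\mathbb C_+$. It has the following properties.

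- **(Y1)** The expansion of $y_j$ holds in closed subsectors of $|\arg\zeta-2j\vartheta|<3\vartheta$. The solutions $y_j,y_{j+1}$ are independent, and $y_{j+1}-y_{j-1}$ is a multiple of $y_j$.
- **(Y2)** $\partial_xy_j=Ly_j$, also for complex $x$.
- **(Y3)** For a real solution and real $x$, $y_0$ is real on $I_n$, and $y_{m+2}=-i\,\overline{y_{m+1}}$ on $I_0$.

**Lemma 2.1 (Growth on a half-line).** *If a real solution of (1.8) is smooth on a closed half-line, then $q=\mathcal O(|x|^{1/(m+1)})$ at infinity. Moreover, $\beta$ and $\beta'$ grow at most polynomially in $x$, locally uniformly for $\zeta\in\mathbb C_+$.*

**Lemma 2.2 (Weyl solutions are canonical).** *If a real solution of (1.8) is smooth on $[x_0,\infty)$, then all $y_j$ of type $+$ with $0\le j\le m+1$ coincide. Their first component is the Weyl solution at $+\infty$. The same holds for $(-\infty,x_0]$ and type $-$.*

**Lemma 2.3 (Monodromy data).** *Let $(-1)^mt_{m+1}>0$. For a real solution of (1.8), put $X=(y_m,y_{m+1})$ in $\mathbb C_+$ and $X(\bar\zeta)=\overline{X(\zeta)}$.*

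1. *Conditions (a) and (b) hold with $w_0=1$. On $I_l$,*
$$2\operatorname{Im}(\bar\psi_+\psi_+')=-v_l,\qquad 2\operatorname{Im}(\bar\chi_+\chi_+')=w_l. \tag{2.2}$$
*If $y_j=y_{j+2}$ for $0\le j\le m-1$, then (c) and (P2) hold as well.*
2. *For a pole-free solution, (c), (P1) and (P2) hold. If $\nu_l>1$, one column of $X$ is $\mathcal O(|\zeta-s_l|^{\nu_l/2})$.*
3. *Let the solution be pole-free and $n\geq1$. If (2.1) with $\zeta=s_n$ has a positive solution on $\mathbb R$, then $J_n=I$. If $J_n=I$, then for every $x$ the product $\psi\chi$ is positive and decreasing on $I_n$.*

**Lemma 2.4 (Solvability).** *The first assertion of Theorem 1.5 holds, with $q=h'$. The solution of the RH problem is the matrix $X$ of Lemma 2.3.*

For even $m$ and $n=0$, (P2) leaves only

$$J_0=\begin{pmatrix}1&-i\\0&1\end{pmatrix}. \tag{2.3}$$

For the parameters of (1.3) with $m=2k$, denote the resulting objects by $X^0,\psi^0,\chi^0,\mathsf h$. Up to a lower unipotent factor on the left, $X^0Te^{-\pi i\sigma_3/4}$ is the matrix $\Psi$ of [Cl12, DLXYZ25]. The kernel of [DLXYZ25] is thus

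$$K^{(k)}(\xi,\eta)=\frac{\psi^0(\xi)\psi^{0\prime}(\eta)-\psi^{0\prime}(\xi)\psi^0(\eta)}{2\pi(\xi-\eta)} . \tag{2.4}$$

For the same parameters, $\gamma_l\le1$ and small $\varepsilon>0$, we also have the positive data

$$\rho_l=1,\quad v_l=0,\quad w_l=1-\gamma_l,\quad P_l=\begin{pmatrix}1&g_l\\0&1\end{pmatrix},\quad g_l=-\frac1{2\pi}\int_{s_l-\varepsilon}^{s_l+\varepsilon}\frac{1-\gamma(\xi)}{\xi-\zeta}\,d\xi . \tag{2.5}$$

**Lemma 2.5 (Differential identity).** *For the data (2.5) with $0\le\gamma_l\le1$, we have $D_\gamma>0$ and $\partial_x\log D_\gamma=\mathsf h-h$. Both $\log D_\gamma$ and $\partial_x\log D_\gamma$ tend to $0$ as $x\to+\infty$.*

### Proof of Theorem 1.5

By Lemma 2.4, only the converse remains. Take $X$ from Lemma 2.3 and put $P_l=X|_{x=0}$. By (Y2), $XP_l^{-1}$ is the transfer matrix of (2.1), which is entire in $\zeta$. This gives (d).

The residue of $A$ at $s_l$ has eigenvalues $\pm\nu_l/2$, where $\nu_l$ is real or purely imaginary. Hence $X=\mathcal O(|\zeta-s_l|^{-\operatorname{Re}\nu_l/2}\,|\log|\zeta-s_l||)$. This gives (P3) directly if $\operatorname{Re}\nu_l<1$, and together with Lemma 2.3(2) if $\nu_l>1$. ∎

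### Proof of Theorem 1.1(1) and (2)

Here $n=0$ and $t_{m+1}=1$, so type $+$ means that $j$ is even.

Let $m$ be even and let $q$ have finitely many real poles. Apply Lemma 2.2 on two half-lines. Each identity $y_j=y_{j+2}$, $0\le j\le m-1$, holds on one of them. By (Y2) it persists under continuation in $x$ around the poles. Lemma 2.3(1) now shows that $X$ solves the RH problem with jump (2.3) at every regular real $x$. By uniqueness $X=X^0$, so $q=\mathsf h'$. The same argument applies to $\mathsf q$, and so $q=\mathsf q$.

Let $m$ be odd, and suppose that $q$ is smooth on some $[x_0,\infty)$. By Lemma 2.2, $y_{m+1}=y_0$, which is real on $\mathbb R$. Then (Y3) gives $y_{m+2}=-iy_{m+1}$, contradicting (Y1). ∎

### Proof of Theorem 1.2 and Corollary 1.3

A pole-free solution of (1.4) solves (1.8) with $r_l=-2\phi_l^2$. The residue $A_l$ of $A$ at $s_l$ is nilpotent and acts by

$$A_lc=2\det(c,\vec\phi_l)\,\vec\phi_l .$$

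We show that $\vec\psi$ is real and entire. By (P2) it is real on $I_n$. Suppose that it is real on $I_l$. Near $s_l$,

$$\vec\psi=E(\zeta)\big(I+A_l\log(\zeta-s_l)\big)c,$$

where $E$ is real and analytic, $\det E=1$, and $c\in\mathbb R^2$. On $I_{l-1}$, (2.2) gives

$$-\tfrac12v_{l-1}=\det(c,\pi A_lc)=2\pi\det(c,\vec\phi_l)^2 .$$

Since $v_{l-1}\ge0$, we get $A_lc=0$. Thus $\vec\psi$ is analytic at $s_l$ and real on $I_{l-1}$.

By induction, $\rho_l=1$ and $v_l=0$ for all $l$. Put $\gamma_l=1-w_l\le1$. With $P_l$ from (2.5), $XP_l^{-1}$ has an isolated singularity of at most logarithmic growth, which is removable. So $X$ solves the RH problem with data (2.5). The residue of $\partial_\zeta X\,X^{-1}$ at $s_l$ then gives

$$-\tfrac12r_l=\frac{\gamma_l-\gamma_{l-1}}{4\pi}\,\psi(x,s_l)^2 . \tag{2.6}$$

Here $\psi(\cdot,s_l)$ is a nonzero real solution of (2.1). Hence $\gamma_l\ge\gamma_{l-1}$. By uniqueness for the RH problem, $\gamma$ determines $q$, and it determines each $\phi_l$ up to sign.

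Conversely, for each sequence in the theorem, Lemma 2.4 and (2.6) produce a pole-free solution of (1.4) with these data. Formula (1.5) follows from Lemma 2.5.

Now let $n=1$. If $\phi_1>0$, then $\gamma_1=1$ by Lemma 2.3(3). Conversely, let $\gamma_1=1$. If $\psi(x,s)=0$ for some $x$, then $\psi\chi\to0$ as $\zeta\downarrow s$, contrary to the same lemma. So $\phi_1$ has no zeros. Integrating (1.5) twice and using Lemma 2.5 gives (1.6). ∎

### Proof of Theorem 1.4

For $2q=u'+u^2$ we have $4\mathcal D=(\partial_x+2u)\partial_x(\partial_x-2u)$. Thus $\mathcal M_j=(\partial_x-2u)\mathcal L_{j-1}$ satisfies

$$\mathcal M_0=-8u,\qquad 4\mathcal M_{j+1}=(\partial_x^2-4u\,\partial_x^{-1}u\,\partial_x)\mathcal M_j,$$

and is odd in $u$. Using $u\mapsto-u$ and $u(x)\mapsto-u(-x)$, we may assume $\alpha\ge0$ and $(-1)^mt_{m+1}>0$. Put $\nu=\alpha+\frac12$ and $2r=x+\sum t_j\mathcal L_{j-1}(q)$. Then (1.7) becomes

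$$r'-2ur=\nu. \tag{2.7}$$

Hence $(q,r)$ solves (1.8) with $n=1$, $s_1=0$ and $\nu_1=\nu$. The vector $(1,u)^{\mathsf T}$ is an eigenvector of the residue of $A$, with eigenvalue $-\nu/2$. In particular, $A$ determines $u$.

*Necessary conditions.* Let $u$ be pole-free. Since $\exp\int u$ is a positive solution of (2.1) at $\zeta=0$, we have $J_1=I$. So $J_0$ is the monodromy matrix at $0$, and its trace is $2\cos\pi\nu$. By (P1) and (P2),

$$\rho_0=\cos\pi\nu+i\kappa,\qquad w_0=1,\qquad v_0=\sin^2\pi\nu-\kappa^2\ge0 \tag{2.8}$$

for some real $\kappa$. The Frobenius solution of size $|\zeta|^{\nu/2}$ corresponds to an eigenvector of $J_0$ with eigenvalue $e^{\pi i\nu}$. There are three cases.

- If $\nu<1$, (2.8) says that $|\kappa|\le\cos\pi\alpha$.
- If $\nu$ is an integer, then $\kappa=v_0=0$, and $e_1$ spans the only eigenspace of $J_0$.
- If $\nu>1$ is not an integer, Lemma 2.3(2) shows that this eigenvector is $e_1$ or $e_2$. It is not $e_2$, because $w_0=1$.

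Thus for $\nu\ge1$ we have $\kappa=\sin\pi\nu$ and $Xe_1=\mathcal O(|\zeta|^{\nu/2})$.

*Uniqueness.* For each admissible $\kappa$ we choose $P_1=\zeta^{\nu\sigma_3/2}C$ as follows. If $\nu\notin\mathbb Z$, write $J_0=(\cos\pi\nu)I+iB$. The matrix $B$ is real, with eigenvalues $\pm\sin\pi\nu$. Take $C\in SL_2(\mathbb R)$ with $CBC^{-1}=(\sin\pi\nu)\sigma_3$; it is upper triangular when $\nu>1$. If $\nu\in\mathbb Z$, take

$$C=\begin{pmatrix}1&\frac{(-1)^{\nu+1}}{2\pi}\log\zeta\\0&1\end{pmatrix}.$$

In all cases the data are positive. The single-valued function $XP_1^{-1}$ is $\mathcal O(|\zeta|^{-\nu})$ if $\nu<1$, and bounded if $\nu\ge1$. So (d) holds, and $\kappa$ determines $X$, $A$ and $u$.

*Existence.* Lemma 2.4, applied to these data, gives a pole-free pair $(q,r)$. Write $X=EP_1$ near $0$. The second column $\vec\phi$ of $E(x,0)$ is real and solves $\vec\phi'=L\vec\phi$ at $\zeta=0$. It is an eigenvector of the residue of $A$ with eigenvalue $-\nu/2$.

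Suppose $\phi(x)=0$. Then the first row of $E\zeta^{\nu\sigma_3/2}$ is $(\mathcal O(\zeta^{\nu/2}),\mathcal O(\zeta^{1-\nu/2}))$. Since either $\nu<1$ or $C$ is upper triangular, $\psi\chi\to0$ as $\zeta\downarrow0$. This contradicts Lemma 2.3(3).

Hence $u=\phi'/\phi$ is pole-free and $2q=u'+u^2$. The first component of the eigenvector equation is (2.7). By the last assertion of Lemma 2.4, this solution has the prescribed $\kappa$. ∎

## 3 Preliminaries

### 3.1 The Lax pair and its canonical solutions

The two equations (1.11) are compatible exactly when

$$(\mathcal D-\zeta\partial_x)\beta=-\tfrac12 . \tag{3.1}$$

For (1.10), the left side telescopes to $\frac12\sum t_j\mathcal L_{j-1}'-\sum r_l'$. So (1.8) implies (3.1).

For any function $b$, put

$$\mathcal Q(b)=\tfrac14b'^2-\tfrac12bb''+(\zeta+2q)b^2,\qquad\text{so that}\quad \mathcal Q(b)'=-2b\,(\mathcal D-\zeta\partial_x)b . \tag{3.2}$$

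Then $\det A=-\mathcal Q(\beta)$. The formal series $\mathcal G=\frac14\sum_{i\ge0}\mathcal L_{i-1}\zeta^{-i}$ is annihilated by $\mathcal D-\zeta\partial_x$. Hence the coefficients of $\mathcal Q(\mathcal G)$ are constant differential polynomials, and setting $q=0$ gives $\mathcal Q(\mathcal G)=\zeta$.

For rational $\beta$ with simple poles $s_l$ and residues $r_l$, formula (1.10) and the first equation in (1.8) are together equivalent to

$$\beta=\zeta^{-1/2}(\partial_\zeta\theta)\,\mathcal G+\mathcal O(\zeta^{-2}). \tag{3.3}$$

It follows that $\mathcal Q(\beta)=(\partial_\zeta\theta)^2+\mathcal O(\zeta^{m-1})$.

Put $\zeta=z^2$ and $y=\zeta^{-\sigma_3/4}N\tilde y$. Then

$$\partial_z\tilde y=\Big(\tilde A+\frac{\sigma_1}{2z}\Big)\tilde y,\qquad \tilde A=-4t_{m+1}z^{2m+2}\big(\sigma_3+\mathcal O(z^{-2})\big).$$

The matrix $\tilde A$ is conjugate to $2zA$, so its eigenvalues are $\mp\partial_z\theta+\mathcal O(z^{-2})$. Diagonalize it by a matrix $I+\mathcal O(z^{-2})$. The other terms are then $\mathcal O(z^{-3})$ on the diagonal and $\mathcal O(z^{-1})$ off it. This yields a formal solution of the form (1.14).

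The existence of the $y_j$, their analytic dependence on $x$, and (Y1) are now the standard facts on an irregular singular point with distinct leading eigenvalues [JMU81, FIKN06].

By compatibility, $(\partial_x-L)y_j$ solves the $\zeta$-equation. It is exponentially small in $S_j$, so it is a multiple of $y_j$. Both $\partial_x\log (y_j)_1$ and $(y_j)_2/(y_j)_1$ equal $\mp\zeta^{1/2}+o(1)$, with the same sign. The multiple is therefore zero, which proves (Y2).

Comparing leading terms gives $y_{j+2m+3}(e^{2\pi i}\zeta)=-iy_j(\zeta)$. For real solutions it also gives $\overline{y_j(\bar\zeta)}=y_{-j}(\zeta)$. These two relations imply (Y3).

### 3.2 Decay of Weyl solutions

A real potential with $|q|\le C(1+|x|)$ is in the limit point case at infinity [CL55, Chapter 9]. The Weyl solution $f$ at $+\infty$, normalized by $f(x_0)=1$, is analytic in $\zeta\in\mathbb C_+$ and satisfies

$$\operatorname{Im}(\bar ff')(x)=-\operatorname{Im}\zeta\cdot\mathcal I(x),\qquad \mathcal I(x)=\int_x^\infty|f|^2 . \tag{3.4}$$

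**Lemma 3.1.** *For $c,\mu>0$ there is $C$ such that, for $x\ge x_0$ and $\operatorname{Im}\zeta\ge c(1+|\zeta|)$,*

$$|\vec f(x,\zeta)|\le C(1+|\zeta|)(1+|x|)^{-\mu}\,|\vec f(x_0,\zeta)| .$$

*The analogous bound holds at $-\infty$.*

*Proof.* For large $x$, we have $|f''|\le C(x+|\zeta|)|f|$ on $[x,2x]$. Interpolation gives $\|f'\|\le C(x+|\zeta|)^{1/2}\|f\|$ in $L^2(x,2x)$. Integrating (3.4) over this interval, we get

$$x\operatorname{Im}\zeta\cdot\mathcal I(2x)\le C(x+|\zeta|)^{1/2}\mathcal I(x).$$

So $\mathcal I(2x)\le Cx^{-1/2}\mathcal I(x)$, uniformly in $\zeta$. By iteration, $\mathcal I(x)/\mathcal I(x_0)$ decays faster than any power.

By (3.4), $\mathcal I(x_0)\le C|\vec f(x_0)|^2$. The Sobolev inequality on $[x,x+1]$ gives $|\vec f(x)|\le C(1+|x|+|\zeta|)\mathcal I(x)^{1/2}$. The lemma follows. ∎

## 4 Growth on a half-line

We begin with a Liouville theorem for the stationary equation.

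**Lemma 4.1.** *Let $q$ be real, smooth and bounded on $\mathbb R$. Let $b=\sum_{i=0}^pb_i(x)\zeta^{p-i}$, where $b_0\neq0$ is constant and all $b_i,b_i'$ are bounded. If $(\mathcal D-\zeta\partial_x)b=0$ and $\mathcal Q(b)=b_0^2\zeta^{2p+1}$, then $b=b_0\zeta^p$ and $q=0$.*

*Proof.* Let $\zeta\in\mathbb C_+$. The map $f\mapsto bf'-\frac12b'f$ preserves the solution space of (2.1). On this space it has trace $0$ and determinant $-\mathcal Q(b)$. By Lemma 3.1 it preserves square integrability at either end. So the two Weyl solutions, which are independent, are eigenvectors:

$$bM_\pm-\tfrac12b'=\mp\omega,\qquad \omega^2=b_0^2\zeta^{2p+1}.$$

Thus $b=2\omega/(M_--M_+)$. The denominator is a Herglotz function, so $b(x,i\varepsilon)=\mathcal O(\varepsilon^{p-1/2})$ as $\varepsilon\downarrow0$. This forces $b=b_0\zeta^p$. The formula for $\mathcal Q(b)$ then gives $q=0$. ∎

### Proof of Lemma 2.1

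Let $d(\zeta)=\prod_l(\zeta-s_l)=\sum_jd_j\zeta^j$ and $p=m+n$. Write $b=d\beta=\sum_{i=0}^pb_i\zeta^{p-i}$, so that $b_0=2t_{m+1}$. With $b_{p+1}=0$, equation (3.1) reads

$$b_0q'=-b_1'+\tfrac12d_p,\qquad \tfrac14b_i'''=2qb_i'+q'b_i+b_{i+1}'-\tfrac12d_{p-i}\quad(1\le i\le p). \tag{4.1}$$

This is an autonomous polynomial system of first order for $(q,b_i,b_i',b_i'')$. After a reflection and a translation, we may take the half-line to be $[0,\infty)$. By (3.2),

$$\mathcal Q(b)(x,\zeta)=\mathcal Q(b)(0,\zeta)+d(\zeta)\int_0^xb(y,\zeta)\,dy . \tag{4.2}$$

Set

$$\mathcal N=|q|^{1/2}+\sum_{i=1}^p\sum_{j=0}^2|b_i^{(j)}|^{1/(2i+j)} .$$

It suffices to show that $\mathcal N(x)\le C(1+x)^{1/(2m+2)}$. Suppose that this fails.

*Choice of points.* For each integer $\ell\ge1$, choose $a_0$ with $\mathcal N(a_0)\ge\ell(1+a_0)^{1/(2m+2)}$. Moving $a_0$ to the left if necessary, we may assume $\mathcal N\le\mathcal N(a_0)$ on $[0,a_0]$.

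If $\mathcal N$ takes the value $2\mathcal N(a_i)$ on $[a_i,a_i+\ell/\mathcal N(a_i)]$, let $a_{i+1}$ be the first point where it does. All $a_i$ lie in $[a_0,a_0+2]$, where $\mathcal N$ is bounded. So the construction stops at some point $a$. With $\lambda=\mathcal N(a)\ge\ell$, we have

$$\mathcal N\le2\lambda\ \text{ on }[0,a+\ell/\lambda],\qquad a\lambda^{-2m-2}\le3\ell^{-2}. \tag{4.3}$$

Since $\lambda\to\infty$ as $\ell\to\infty$, also $a\to\infty$.

*Rescaling.* Define

$$\tilde q(y)=\lambda^{-2}q(a+y/\lambda),\qquad \tilde b(y,\zeta)=\lambda^{-2p}\,b(a+y/\lambda,\lambda^2\zeta).$$

These functions satisfy (4.1) with the $d_j$ replaced by constants tending to $0$. Their size $\tilde{\mathcal N}$ satisfies $\tilde{\mathcal N}(0)=1$, and $\tilde{\mathcal N}\le2$ on $[-a\lambda,\ell]$. By the Arzelà–Ascoli theorem, a subsequence converges locally uniformly to a solution of the homogeneous system on $\mathbb R$ with the same bounds.

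By (4.2) and (4.3), for fixed $\zeta$ the rescaled form $\mathcal Q$ satisfies

$$\mathcal Q(\tilde b)(0,\zeta)=\lambda^{-4p-2}\mathcal Q(b)(0,\lambda^2\zeta)+\mathcal O(a\lambda^{-2m-2})\longrightarrow b_0^2\zeta^{2p+1}.$$

For the limiting solution, $\mathcal Q$ is independent of $y$ by (3.2). Lemma 4.1 therefore gives $\tilde{\mathcal N}\equiv0$ in the limit. This contradicts $\tilde{\mathcal N}(0)=1$. ∎

## 5 Monodromy data of pole-free solutions

### Proof of Lemma 2.2

By Lemma 2.1, Section 3.2 applies. Let $f$ be the Weyl solution at $+\infty$ with $f(x_0,\zeta)=1$. Both $\partial_\zeta f$ and, by (3.1), $\beta f'-\frac12\beta'f$ solve

$$g''=(\zeta+2q)g+f .$$

Both are square integrable at $+\infty$, by Lemmas 2.1 and 3.1 and Cauchy's formula in $\zeta$. Their difference is therefore $c(\zeta)f$, with $c$ analytic in $\mathbb C_+$. Thus $y=e^{-\int c\,d\zeta}\vec f$ solves $\partial_\zeta y=Ay$ in $\mathbb C_+$.

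Let $0\le j\le m+1$ have type $+$. The sector $S_j$ contains a ray in $\mathbb C_+$. If $y$ were not a multiple of $y_j$, it would be asymptotic on this ray to a multiple of the second formal column. Then $M_+\sim\zeta^{1/2}$ on the ray, which contradicts $\operatorname{Im}M_+<0$.

So all these $y_j$ are proportional to $y$. They are equal, because $y_j$ and $y_{j+2}$ have the same expansion in $S_{j+1}$. At $-\infty$ the argument is the same, using $\operatorname{Im}M_->0$. ∎

### Proof of Lemma 2.3

(1) The index $m$ has type $+$, so $\det X=1$. The matrices $X_+$ and $X_-=\overline{X_+}$ both solve (1.11) on $I_l$. Hence $J_l=X_-^{-1}X_+$ is constant, with $\det J_l=1$ and $\bar J_l=J_l^{-1}$. This is the form (1.13). Computing $\det(\vec\psi_-,\vec\psi_+)$ and $\det(\vec\chi_-,\vec\chi_+)$ gives (2.2).

By (Y1), $y_m=y_{m+2}+i\rho\,y_{m+1}$ for some $\rho$. By (Y3), on $I_0$ this reads $\vec\psi_+=i(\rho\vec\chi_+-\vec\chi_-)$. Its complex conjugate is $\vec\chi_+=-i\vec\psi_-+\bar\rho\vec\chi_-$. So $w_0=1$, $\rho_0=\rho$, and $XT=(y_{m+2},y_{m+1})$ in $\Omega_+$.

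Suppose that $y_j=y_{j+2}$ for $0\le j\le m-1$. Then (Y1) gives (1.14) on the closure of $\Omega_+$ and on $0\le\arg\zeta\le\pi-\vartheta$. Moreover, $y_0$ is the first column of $X$ for even $m$ and the second for odd $m$. It is real on $I_n$, which gives (P2).

(2) By Lemma 2.2, part (1) applies in full, and $\psi,\chi$ are the Weyl solutions at $+\infty$ and $-\infty$. In $\mathbb C_+$ we have $\operatorname{Im}(\bar\psi\psi')<0<\operatorname{Im}(\bar\chi\chi')$. So (2.2) gives (P1). Moreover,

$$\psi\chi=\frac1{M_--M_+},\qquad \psi'\chi'=\frac1{M_+^{-1}-M_-^{-1}} . \tag{5.1}$$

Both denominators are Herglotz functions. Hence both products are $\mathcal O(1/\varepsilon)$ at $\zeta=s_l+i\varepsilon$.

Let $\nu_l>1$. Every solution that is not $\mathcal O(|\zeta-s_l|^{\nu_l/2})$ is asymptotic to a nonzero multiple of $(\zeta-s_l)^{-\nu_l/2}e$, for one fixed vector $e\neq0$. If both columns were of this kind, one of the products (5.1) would have size $\varepsilon^{-\nu_l}$, a contradiction.

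(3) If $f$ is a positive solution, then $\langle(H+s_n)g,g\rangle=\int|g'-gf'/f|^2\ge0$ for $g\in C_c^\infty(\mathbb R)$. The operator $H$ is essentially self-adjoint on this domain, since both ends are limit point. So $H+\zeta$ is invertible for $\zeta>s_n$. The diagonal of its Green function is $\psi\chi$, which therefore has no jump on $I_n$. By (P2), that jump equals $-iw_n\psi^2$ for even $m$ and $-iv_n\chi^2$ for odd $m$. Hence $J_n=I$.

If $J_n=I$, the Herglotz function $-\psi\chi$ is real and analytic on $I_n$, and so it increases there. Since $\psi\chi\sim\frac12\zeta^{-1/2}$ as $\zeta\to+\infty$, the product is positive on $I_n$. ∎

## 6 Solvability and the Fredholm determinant

### 6.1 A vanishing lemma

**Lemma 6.1.** *For positive data, a row vector $(f,g)$ that satisfies (a), (b), (d) and $(f,g)Te^{\theta\sigma_3}=\mathcal O(\zeta^{-3/4})$ is zero.*

*Proof.* For $\eta=\pi-|\arg\zeta|$ we have $\operatorname{Re}\zeta^{j+1/2}=(-1)^j|\zeta|^{j+1/2}\sin((j+\frac12)\eta)$. Since $(-1)^mt_{m+1}>0$, for large $\zeta\in\Omega_\pm$,

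$$\operatorname{Re}\theta\le-c\,\eta\,|\zeta|^{m+3/2}. \tag{6.1}$$

Hence $fe^{\theta}$ and $ge^{-\theta}$ are $\mathcal O(\zeta^{-3/4})$ in all directions.

The function $\Phi(\zeta)=f(\zeta)\overline{g(\bar\zeta)}$ is $\mathcal O(\zeta^{-3/2})$ at infinity. By (P3) it is $\mathcal O(|\zeta-s_l|^{-\delta})$ at $s_l$. So $\int_{\mathbb R}\Phi_\pm=0$. By (1.13),

$$\Phi_+-\Phi_-=-i\big(w_l|f_-|^2+v_l|g_-|^2\big)\quad\text{on }I_l .$$

By (P1) and $w_0=1$, both $f_-$ and $v_0g_-$ vanish on $I_0$. Then $f_+=0$ there too, and $f\equiv0$.

Now $g_+=\bar\rho_0g_-$ on $I_0$. So for large $|\zeta|$, the function $ge^{-\theta}$ continues from $\mathbb C_+$ into $\Omega_-$ as $\bar\rho_0ge^{\theta}$. By (6.1), it is bounded for $\vartheta\le\arg\zeta\le\pi+\vartheta$, and it is $\mathcal O(e^{-c|\zeta|^{3/2}})$ on the last ray. A nonzero bounded analytic function in a half-plane with a half-disc removed has a convergent logarithmic boundary integral. So $g=0$ in $\mathbb C_+$, and then also in $\mathbb C_-$. ∎

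### 6.2 Proof of Lemma 2.4

*Uniqueness.* Any solution has determinant $1$. For two solutions, $\tilde XX^{-1}$ is entire and equals

$$\zeta^{-\sigma_3/4}\big(I+(\tilde h-h)\sigma_1\zeta^{-1/2}+\mathcal O(\zeta^{-1})\big)\zeta^{\sigma_3/4}. \tag{6.2}$$

Liouville's theorem applied to the $(1,2)$ entry gives $\tilde h=h$, and then $\tilde X=X$. In particular $\overline{X(\bar\zeta)}=X(\zeta)$.

*Existence.* Far out on the negative axis, $XT$ has jump $T_-^{-1}J_0T_+=-i\sigma_1$. This is also the jump of $W=\zeta^{-\sigma_3/4}Ne^{-\theta\sigma_3}$. The other jumps of $XTW^{-1}$ near infinity lie on the rays $\arg\zeta=0,\pm(\pi-\vartheta)$. They are exponentially close to $I$, by (P2) and (6.1). Solving the small norm problem [De99] on the parts $|\zeta|\ge R$ of these rays gives a local solution

$$P_\infty=(I+\mathcal O(\zeta^{-1}))\,WT^{-1}.$$

It has determinant $1$, is smooth in $x$, and has a complete asymptotic expansion.

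We now have local solutions of determinant $1$ near every point of the sphere: $P_\infty$, the $P_l$, and piecewise constant matrices elsewhere. Their ratios define a holomorphic vector bundle of rank two and degree zero. By the Birkhoff–Grothendieck theorem, either it is trivial or it has a nonzero section vanishing at $\infty$. Lemma 6.1 excludes the second case.

So there is a solution $\hat X$ of (a), (b), (d) with $\hat XT=(I+X_{-1}/\zeta+\cdots)W$. It is smooth in $x$, because a factorization with zero partial indices depends smoothly on parameters. With $h=(X_{-1})_{12}$, the matrix $X=\left(\begin{smallmatrix}1&0\\h&1\end{smallmatrix}\right)\hat X$ satisfies (1.14).

*The differential equations.* The function $X'X^{-1}$ is entire. By (1.14) it equals $L$ for a real function $q$. Substituting the expansion of $\psi$ into (2.1) gives $q=h'$.

The function $A=\partial_\zeta X\,X^{-1}$ is real, rational and traceless, with at most simple poles at the $s_l$. Compatibility shows that it has the form (1.11) and that (3.1) holds. Taking residues in (3.1) gives $\mathcal Dr_l=s_lr_l'$.

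Since $\det X=1$, we have $\mathcal Q(\psi\chi)=\frac14$. This identity determines the expansion of $\psi\chi$ recursively from its leading term. Hence $2\zeta^{1/2}\psi\chi\sim\mathcal G$ in $S_0\cap\mathbb C_+$. Therefore $\beta=\psi\chi\,\partial_\zeta\log(\chi/\psi)$ satisfies (3.3), and (1.8) follows.

Finally, (1.14) identifies the columns of $X$ with $y_m$ and $y_{m+1}$. ∎

### 6.3 Proof of Lemma 2.5

We follow the derivation of the $x$-identity in [DLXYZ25]. The operator $\mathbb K_\gamma=\gamma^{1/2}\mathbb K^{(k)}\gamma^{1/2}$ has kernel $\mathbf f(\xi)^{\mathsf T}\mathbf g(\eta)/(\xi-\eta)$, where

$$\mathbf f=\gamma^{1/2}(\psi^0,\psi^{0\prime})^{\mathsf T},\qquad \mathbf g=\frac{\gamma^{1/2}}{2\pi}(\psi^{0\prime},-\psi^0)^{\mathsf T}.$$

We have $I-2\pi i\,\mathbf f\mathbf g^{\mathsf T}=X^0_-\left(\begin{smallmatrix}1&i\gamma\\0&1\end{smallmatrix}\right)(X^0_-)^{-1}$.

If $F=\mathbb K_\gamma F$, the row vector $\big(\int F\mathbf g^{\mathsf T}(\xi-\zeta)^{-1}d\xi\big)X^0$ satisfies the hypotheses of Lemma 6.1 for the data (2.5). So $F\mathbf g=0$, and $F=0$. Thus the real number $D_\gamma$ never vanishes. Deforming $\gamma$ to $0$ shows that it is positive.

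Put $\mathbf F=(I-\mathbb K_\gamma)^{-1}\mathbf f$. By [DIZ97, Lemma 2.12], $Y=I-\int\mathbf F\mathbf g^{\mathsf T}(\xi-\zeta)^{-1}d\xi$ has jump $I-2\pi i\,\mathbf f\mathbf g^{\mathsf T}$. By uniqueness,

$$X=\begin{pmatrix}1&0\\a&1\end{pmatrix}YX^0,\qquad h=\mathsf h+a,\qquad a=\int\mathbf F_1\mathbf g_2=-\frac1{2\pi}\big\langle(I-\mathbb K_\gamma)^{-1}\mathbf f_1,\mathbf f_1\big\rangle .$$

By (2.1), $\partial_xK^{(k)}(\xi,\eta)=-\frac1{2\pi}\psi^0(\xi)\psi^0(\eta)$. Hence $\partial_x\log D_\gamma=-a=\mathsf h-h$.

Choose $x_1$ with $s_1+2\mathsf q\ge1$ on $[x_1,\infty)$. For $\xi\ge s_1$, the point $-\xi$ lies below the Dirichlet spectrum on this half-line. So $\psi^0(\cdot,\xi)$ is still the square integrable solution. Comparison with $f''=f$ gives

$$|\psi^0(x,\xi)|\le e^{x_1-x}|\psi^0(x_1,\xi)|,$$

and $\psi^{0\prime}\to0$ by convexity. Thus $K^{(k)}(\xi,\eta)=\frac1{2\pi}\int_x^\infty\psi^0(y,\xi)\psi^0(y,\eta)\,dy$. Both the trace norm of $\mathbb K_\gamma$ and $a$ are therefore $\mathcal O(e^{-2x})$. ∎

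## 7 Solutions without poles on a half-line

We prove Theorem 1.1(3). Let $m=2k$, and for $1\le j\le m$ put

$$U_j=\{|\zeta|>1,\ |\arg\zeta-2j\vartheta|<\tfrac32\vartheta\}\subset\mathbb C_+ .$$

At $+\infty$ we use the $k$ odd indices $j$ and set $E=e_1e_2^{\mathsf T}$. At $-\infty$ we use the $k$ even indices and set $E=e_2e_1^{\mathsf T}$.

Let $q$ be a real solution without poles near the chosen end. In $\mathbb C_+$, outside the selected domains $U_j$, define $Z=(y_0,y_{m+1})$. In $U_j$, replace by $y_j$ the second column (at $+\infty$) or the first column (at $-\infty$). By Lemma 2.2 and (Y1), $\det Z=1$ and

$$Z=(y_0,y_{m+1})(I+c_jE)\quad\text{in }U_j .$$

The numbers $c_j\in\mathbb C$ are, up to sign, sums of Stokes multipliers. They are independent of $x$ by (Y2). Extend $Z$ to $\mathbb C_-$ by conjugation.

The solution $y_0$ is real on $\mathbb R$, and $y_{m+1}$ satisfies the second identity in (2.2) with $w_0=1$. So $Z$ has the jump (2.3) on $\mathbb R$.

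The matrix $Z$ also satisfies (1.14). On $\overline{U_j}$ this is (Y1). In $\Omega_+$ we have $ZT=(y_{m+2},y_{m+1})$. In the remaining sectors, a column can differ from a canonical solution with the required expansion only by a multiple of the exponentially small solution.

As in (6.2), the function

$$Y=\begin{pmatrix}1&0\\ \mathsf h-h&1\end{pmatrix}Z\,(X^0)^{-1}$$

tends to $I$ at infinity, and $\zeta Y_{12}\to h-\mathsf h$. Its only jumps are $I+c_jX^0E(X^0)^{-1}$ on the positively oriented contours $\partial U_j$, and their reflections in $\mathbb C_-$.

The entries of $X^0E(X^0)^{-1}$ are products of components of $\vec\psi^0$ (at $+\infty$) or of $\vec\chi^0$ (at $-\infty$). In each case this is the Weyl solution at the chosen end, and for fixed $x$ it decays exponentially along $\partial U_j$. By Lemma 3.1, the jumps minus $I$ and their $x$-derivatives are $\mathcal O(|x|^{-\infty})$ in $L^1\cap L^\infty$, with any polynomial weight in $\zeta$.

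Small norm theory now shows that, for large $|x|$, the $c_j$ determine $Y$ and hence $q$. It also gives

$$q-\mathsf q=(h-\mathsf h)'=\mathcal O(|x|^{-\infty}).$$

Conversely, for any $(c_j)\in\mathbb C^k$, the small norm problem for $Y$ is solvable near the chosen end, and it defines $h$ and $Z$. The jumps of $Z$ are constant. The argument of Section 6.2 therefore produces a real solution of (1.3) that is smooth near that end. By (1.14), its canonical solutions are the corresponding columns of $Z$. So it has the prescribed $c_j$. ∎
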